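\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{defn}{Definition}[section]
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{rem}[defn]{Remark}
\newtheorem{conj}[defn]{Conjecture}

\newcommand{\Q}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Af}{\mathbb A_f^p}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\XX}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\RR}{\mathcal R}
\newcommand{\UU}{\mathcal U}
\newcommand{\TT}{\mathcal T}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
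\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\cl}{cl}

\title{Higher Chow cycles on powers of Abelian surfaces and the non-Archimedean Hodge-$\D$-conjecture in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be any Abelian surface with good reduction over a $p$-adic field. We show that for every divisor $D$ on the special fibre and every $j$, the cycle $D\times\dots\times D$ is the boundary of an element of $CH^{j+1}(A^j,1)\otimes\Q$. When the moduli of $A$ are algebraically independent, these cycles generate the whole image of the boundary map on every power of $A$. We deduce that the boundary map is surjective in every codimension for all powers of an elliptic curve, and of an Abelian surface with quaternionic or complex multiplication.
\end{abstract}

\section{Introduction}

This paper extends the non-Archimedean Hodge-$\D$ theorem for Abelian surfaces from divisors to cycles of arbitrary codimension on their powers. Chow groups have rational coefficients unless we say otherwise.

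Let $K$ be a finite extension of $\Q_p$ with residue field $\F$. Let $Y$ be a variety over $K$ with a smooth projective model, and let $\mathcal Y_p$ be the special fibre. The rational part of the conjecture stated in \cite{sree} reads as follows.

\begin{conj}\label{conj}
If $Y$ is defined over a number field, then the boundary map of the localization sequence
$$CH^{m+1}(Y,i)\stackrel{\partial}{\longrightarrow}CH^{m}(\mathcal Y_p,i-1)$$
is surjective for all $m\geq0$ and $i\geq1$.
\end{conj}

The earlier results closest to ours are these.
\begin{itemize}
\item For $m=i=1$, Mildenhall \cite{mild} and Flach \cite{flac} treated the square of a modular elliptic curve, and Spiess \cite{spie} a product of two elliptic curves.
\item For $m=i=1$, Sreekantan \cite{sree} treated simple principally polarized Abelian surfaces, with $p$ odd and the reduction not supersingular.
\item For the real regulator, Chen and Lewis treated general $K3$ and Abelian surfaces \cite{chle}, and found an indecomposable class on the square of a $K3$ surface \cite{chle2}.
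\item For the generic product $A$ of two elliptic curves, Sreekantan \cite{sree2} conjectures the existence of elements of $CH^{j+1}(A^j,1)$ with prescribed boundaries along Hecke correspondences. He constructs such elements for $j=1$ and reports a construction for $j=2$.
\item Asakura and Saito \cite{assa} showed that surjectivity can fail for surfaces with transcendental moduli.
\end{itemize}

There is no formal passage from $A$ to its powers, since a product of two elements of $CH^*(-,1)$ lies in $CH^*(-,2)$. Our main theorem is the following.

\begin{thm}\label{main}
Let $A$ be an Abelian surface over $K$ with good reduction $\A_p$. For every $j\geq1$ and every divisor $D$ on $\A_p$, the cycle $D^{\times j}=D\times\dots\times D$ lies in the image of
$$CH^{j+1}(A^j,1)\stackrel{\partial}{\longrightarrow}CH^j(\A_p^j).$$
\end{thm}

The case $j=1$ is the theorem of \cite{sree}, with no condition on $p$, the polarization or the type of the reduction. As there, it implies by \cite[\S4]{spie} that the kernel of $CH^2(\A)\to CH^2(A)$, with integral coefficients, is a finite $p$-group.

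Call a cycle class on $\A_p^n$ \emph{symmetric} if, over $\bar\F$, it is a linear combination of classes $\Gamma_*(D^{\times j})$, where $j\geq0$, $D$ is a divisor, and $\Gamma$ is the specialization of a cycle on $(A^j\times A^n)_{\bar K}$. The next theorem shows that Theorem \ref{main} is the best possible statement for arbitrary Abelian surfaces over $K$.

\begin{thm}\label{exact}
Every symmetric class in $CH^m(\A_p^n)$ is a boundary. If $A$ is principally polarized and its moduli point has transcendence degree $3$ over $\Q$, then conversely every boundary in $CH^m(\A_p^n)$ is symmetric, for all $m$ and $n$.
\end{thm}

When there are enough endomorphisms we obtain all of Conjecture \ref{conj}.

\begin{cor}\label{powers}
Let $A$ be an elliptic curve, or an Abelian surface which over $\bar K$ has Picard number at least $3$ or complex multiplication. Suppose that $A$ has good reduction. Then
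$$CH^{m+1}(A^n,i)\stackrel{\partial}{\longrightarrow}CH^{m}(\A_p^n,i-1)$$
is surjective for all $n\geq1$, $m\geq0$ and $i\geq1$.
\end{cor}

We do not prove Conjecture \ref{conj} for the powers of the remaining Abelian surfaces. By Remark \ref{fails}, a proof for all of them would have to use that they are defined over number fields. Nor do we prove that the integral cokernel of $\partial$ is finite in higher codimension.

The argument runs as follows. Section 3 collects facts about Abelian surfaces and Kuga--Satake varieties. In Section 4 we use the fact that a pencil of curves of self-intersection $2d$ on a $K3$ surface cannot have $k=2d+1$ base points, unless it has a fixed component. This gives a higher Chow cycle on the $k$-th power of the universal $K3$ surface, with a non-zero boundary along one Noether--Lefschetz divisor $Z$. In Section 5 we show that the $p$-adic boundary of such a cycle has a logarithmic singularity along $Z$. In Section 6 we find $K3$ surfaces isogenous to the Kummer surface of $A$ which approach $Z$ $p$-adically without lying on it, and read off $D^{\times j}$ from the singularity. Sections 7 and 8 contain the proofs of the results above and a variant for elliptic $K3$ surfaces.

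Several ideas come from elsewhere. The passage through the Kummer surface is as in \cite{sree}. Relations on powers of the universal $K3$ surface with Noether--Lefschetz terms were found, by another method, by Pandharipande and Yin \cite{payi}. Moving a point by self-isogenies of its reduction is modelled on Chai \cite{chai}, and Proposition \ref{log} is a variant of Kisin's local constancy theorem \cite{kisi1}. The use of generic monodromy in Theorem \ref{exact} is in the spirit of \cite{assa}.

\section{Notation}
\begin{itemize}
\item $\OO$, $\mathfrak m$, $\F$ -- the ring of integers of $K$, its maximal ideal and its residue field.
\item $\breve K$, $\breve\OO$ -- the completed maximal unramified extension and its integers.
\item $v$ -- the valuation on $\bar K$ with $v(p)=1$.
\item $\ell$ -- a prime different from $p$. A subscript $\ell$ denotes an $\ell$-adic realization, and $V_\ell B$ is the rational Tate module of $B$.
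\item $\HH^m(Y)$ -- the group $H^{2m}(\bar Y,\Q_\ell(m))$. A bar denotes base change to the algebraic closure.
\item $\End^0$ -- endomorphisms tensored with $\Q$.
\item $\Sym^jV$ -- symmetric tensors in $V^{\otimes j}$, multiplied as polynomials, so that $u^j=u^{\otimes j}$.
\end{itemize}
We fix an isomorphism $\bar K\simeq\C$. Varieties over $K$ then have Betti cohomology, and any finite collection of complex varieties, morphisms and cycles is defined over a finite extension of $K$. Standard facts on $K3$ surfaces can be found in \cite{huyb}.

\section{Abelian surfaces}

\subsection{Cycles on the special fibre}

\begin{thm}[Tate, Zarhin, Kahn]\label{kahn}
Let $Y$ be a power of an Abelian variety of dimension at most $2$ over a finite field. Then $CH^m(Y)\otimes\Q_\ell$ maps isomorphically onto the Frobenius invariants of $\HH^m(Y)$, and $CH^m(Y,i)=0$ for $i>0$.
\end{thm}

Indeed, the Tate conjecture holds for $Y$ by \cite{tate} and \cite[Theorem 1.1]{zarh}. For an Abelian variety it implies that rational and numerical equivalence agree and that the higher Chow groups are torsion \cite[Th\'eor\`eme 1.10, Corollaire 2.2]{kahn}.

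\subsection{The N\'eron--Severi group}

Let $h$ be a polarization of the Abelian surface $A$. Denote its orthogonal complements by
$$V_A\subset H^2(A,\Q(1)),\qquad L_A\subset NS(\bar\A_p)\otimes\Q=CH^1(\bar\A_p).$$
The space $V_A$ has signature $(2,3)$, and $L_A$ is negative definite. The polarization identifies them with the Rosati-symmetric elements of trace zero in $\End H_1(A,\Q)$ and in $\End^0(\bar\A_p)$. Such an element satisfies $u^2=-(u,u)/(h,h)$. This gives the classical identifications
$$\Cl^+(V_A)=\End H_1(A,\Q),\qquad GSpin(V_A)=GSp(H_1(A,\Q)),$$
where $\Cl^+$ is the even Clifford algebra. They are not affected by rescaling the form on $V_A$.

\subsection{The Kummer surface and its Kuga--Satake variety}

Let $X$ be a $K3$ surface over $K$ with an ample class $H_0$, and let $V=H_0^\perp\subset H^2(X,\Q(1))$. The group $G=GSpin(V)$ acts on $\Cl(V)$ by left multiplication. The Hodge structure of $V$ has a unique lift $x$ to $G_{\mathbb R}$ for which $\Cl(V)$ is of type $\{(-1,0),(0,-1)\}$. Then $\Cl(V)=H_1(B,\Q)$ for an Abelian variety $B$, defined up to isogeny, the \emph{Kuga--Satake variety}. It has a polarization form $\psi$ which $G$ preserves up to the spinor norm.

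Left multiplication makes $V$ a sub-Hodge structure of $\End H_1(B,\Q)$. In particular, the space $V^{\rm alg}$ of divisor classes in $V$ lies in $\End^0(\bar B)$.

\begin{defn}\label{special}
Suppose that, over a finite extension of $K$, the variety $B$ has good reduction $\B_p$ and the inclusion $V_\ell\subset\End(V_\ell B)$ is Galois equivariant. A \emph{special space} for $(X,H_0)$ is a subspace $L\subset\End^0(\bar\B_p)$ which contains $V^{\rm alg}$, acts on $H_1(B,\Q)\otimes\Af$ through $V\otimes\Af$, and on which the resulting quadratic form is rational and negative definite.
\end{defn}

Now let $X$ be the Kummer $K3$ surface of $A$. Then $H^2(X,\Q(1))=V_A\oplus N$, where the form on $V_A$ is doubled and $N$ is spanned by $h$ and the sixteen exceptional curves. The space $N$ has signature $(1,16)$, so it contains a non-zero isotropic class. Choose an ample class $H_0\in N$. Then $V=V_A\oplus W$, with $W\subset N$ negative definite.

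\begin{lem}\label{kummer}
The suppositions of Definition \ref{special} hold for the Kummer surface, and $L_A\oplus W$ is a special space. Its map to $V_\ell$ is the cycle class map.
\end{lem}

\begin{proof}
The algebra $\Cl(V)$ is a left module over $\Cl^+(V_A)=\End H_1(A,\Q)$, so it has the form $H_1(A,\Q)\otimes\Q^r$. By uniqueness, $x$ is the homomorphism to $GSpin(V_A)_{\mathbb R}$ which defines the Hodge structure of $A$. Hence $B$ is isogenous to $A^r$.

Let $z$ be the product of an orthogonal basis of $V_A$. It is odd, invertible and central in $\Cl(V_A)$. For $u\in V_A$, the element $uz\in\Cl^+(V_A)$ acts on $H_1(A,\Q)$ as a fixed multiple of $u$, because the representation $V_A$ occurs only once in $\End H_1(A,\Q)$. Left multiplication by $z^{-1}$ commutes with $\Cl^+(V_A)$. Hence $u$ acts on $\Cl(V)$ as $u\otimes\epsilon$, for a fixed matrix $\epsilon\in M_r(\Q)$.

The same formula maps $L_A$ to $\End^0(\bar\A_p^r)$, compatibly with the adelic realizations. It also gives the Galois equivariance on $V_{A,\ell}$. The elements of $W$ are divisor classes on $X$ and quasi-endomorphisms of $B$, and both are defined over a finite extension.
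\end{proof}

\section{Pencils of curves on $K3$ surfaces}

In this section we work over $\C$. Fix $d\geq2$ and put $k=2d+1$. Let $\Lambda=\ZZ C\oplus\ZZ F$ be the lattice with
$$C^2=-2,\qquad F^2=0,\qquad C\cdot F=d+1.$$
Put $H=C+F$, so that $H^2=2d$ and $H\cdot C=d-1$. Let
$$\gamma=C-\tfrac{d-1}{2d}H$$
be the projection of $C$ to $H^\perp$. The equation $(aC+bF)^2=-2$ reads $a(a-(d+1)b)=1$, so $\pm C$ are the only roots. As $H\cdot C\neq0$, the surjectivity of the period map gives a $K3$ surface with Picard group $\Lambda$ on which $H$ is ample.

Let $(\XX,H)\to S$ be a connected affine \'etale neighbourhood of this surface in the moduli stack of polarized $K3$ surfaces. We choose it so that $C$ deforms along a smooth irreducible divisor $Z=\{f=0\}$. The geometric generic fibres over $S$ and $Z$ have Picard groups $\ZZ H$ and $\Lambda$. Let $\mathbb V$ be the local system of primitive parts of $H^2(X_s,\Q(1))$. It has rank $21$. Over any dense Zariski open subset of $S$, the Zariski closure of its monodromy group contains $SO(\mathbb V_s)$.

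\subsection{Base points}

\begin{lem}\label{pencil}
On the geometric generic fibre over $S$, every pencil in $|H|$ has at most $2d$ base points. On the geometric generic fibre over $Z$, the same holds for all pencils but one, whose base locus is a smooth rational curve of class $C$.
\end{lem}

\begin{proof}
A pencil without fixed component has at most $H^2=2d$ base points. A pencil with a fixed component has no integral member. This settles the case $\Pic=\ZZ H$.

If $\Pic=\Lambda$, then $C$ is the class of the only $(-2)$-curve. The class $F$ is effective, nef and primitive, so $|F|$ is a pencil without base points. Let $aC+bF$ be the class of an integral curve other than $C$. Intersecting with $F$ and $C$ gives $a\geq0$ and $(d+1)b\geq2a$, whence $b\geq1$. So the non-integral members of $|H|$ form exactly the pencil $C+|F|$.
\end{proof}

\subsection{The harmonic projector}

Let $R$ be the local ring of $S$ at the generic point of $Z$, and $\kappa$ its residue field. Write $\XX_R^n$ for the fibre powers over $R$, and $i$ for the inclusions of their closed fibres. Three general sections of a large multiple of $H$ have no common zero on $\XX_R$, so $H^3=0$. Put $o=H^2/2d$. The correspondence
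$$\pi=\Delta-o\times1-1\times o-\tfrac1{2d}H\times H\ \in CH^2(\XX_R^2)$$
is a symmetric projector which kills all powers of $H$. It defines a relative Chow motive $M$ with realization $\mathbb V$. This motive has a symmetric self-duality and dimension $21$.

On $\Sym^\bullet M$ we have multiplication by the quadratic tensor $q$, which is the cycle $\pi$, and the contraction $\nabla$, normalized like the Laplacian. As for polynomials in $21$ variables,
\begin{equation}\label{comm}
\nabla q-q\nabla=4n+42\quad\text{on }\Sym^nM,
\end{equation}
since this identity involves only permutations, the duality and the dimension. Put $c_{n,a}=2a(2n-2a+19)$. Induction on $n$, using \eqref{comm} and $c_{n,a+1}=c_{n-2,a}+c_{n,1}$, shows that $\prod_{1\leq a\leq n/2}(\nabla q-c_{n,a})=0$ on $\Sym^{n-2}M$. Therefore
$$\Pi=\prod_{a=1}^{d}\Bigl(1-\frac{q\nabla}{c_{k,a}}\Bigr)\in\End(\Sym^kM)$$
satisfies $\Pi\circ q=0$. We regard $\Pi$ as a correspondence on $\XX_R^k$, by first applying $\pi^{\otimes k}$ and symmetrizing. In cohomology it projects onto the harmonic tensors of degree $k$, and $\Pi(t)\equiv t$ modulo $q$ for $t\in\Sym^k\mathbb V_s$.

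\subsection{A cycle on the universal family}

\begin{thm}\label{cycle}
After shrinking $S$ around the generic point of $Z$, there is an element
$$\xi=\Pi\xi\in CH^{k+1}(\XX^k|_{S\setminus Z},1)$$
whose boundary along $Z$ has cohomology class $\Pi(\gamma^k)$ in every fibre.
\end{thm}

\begin{proof}
Let $\Gr$ be the Grassmannian over $R$ of pencils in $|H|$, with tautological subbundle $\mathcal E$. Since $h^0(H)=d+2$, it has relative dimension $2d=k-1$. On $\Gr\times_R\XX_R^k$, evaluation at the $k$ points is a section of the bundle $\bigoplus_{a=1}^k\mathcal E^\vee\otimes H_a$ of rank $2k$, where $H_a$ is pulled back from the $a$-th factor. It vanishes where all $k$ points are base points of the pencil.

Restrict to the open set where the points are distinct. By Lemma \ref{pencil}, the zero locus there is a dense open subset of $\{C+|F|\}\times C^k$ in the closed fibre. This is irreducible of codimension $2k$. So on this open set the top Chern class is $\mu$ times its class, for an integer $\mu>0$. Now apply the localization sequence and push forward to $\XX_R^k$. We get
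\begin{equation}\label{bezout}
\mu\, i_*(C^{\times k})=Q(H_1,\dots,H_k)+\sum_{a<b}\delta_{ab*}\alpha_{ab}
\end{equation}
in $CH^{k+1}(\XX_R^k)$. Here $Q$ is a polynomial, the $\delta_{ab}:\XX_R^{k-1}\to\XX_R^k$ are the diagonals, and the $\alpha_{ab}$ are some cycles. The projector $\Pi$ kills $Q(H_1,\dots,H_k)$.

To treat the other terms we use the relation of Beauville and Voisin \cite[Proposition 3.2]{bevo}. On the cube of a $K3$ surface the small diagonal is
$$\Delta_{123}=\Delta_{12}o_3+\Delta_{13}o_2+\Delta_{23}o_1-o_1o_2-o_1o_3-o_2o_3.$$
This holds on the geometric generic fibre of $\XX_R^3$, and so on the generic fibre, as our coefficients are rational. Apply $\pi$ to the last two factors. For the diagonal $\delta:\XX_R\to\XX_R^2$ we obtain
$$(\pi\otimes\pi)\circ\delta_*=o\times\pi+i_*\Theta,\qquad\Theta\in CH^3(\XX_\kappa^3).$$
The first term contributes a multiple of $q$ to the symmetrization of $\pi^{\otimes k}\delta_{12*}\alpha_{12}$. The projection formula therefore gives
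$$\Pi\,\delta_{12*}\alpha_{12}=i_*\beta_{12},\qquad \beta_{12}=\Pi\,(\Theta\otimes{\rm id})_*\,i^*\alpha_{12}.$$

We claim that $\beta_{12}$ is homologically trivial. Spread all cycles out and take a general $s\in Z$. The class of $\alpha_{12}$ in the fibre at $s$ is invariant under monodromy on an open subset of $S$, hence under $SO(\mathbb V_s)$. So
$$t\longmapsto\Pi\,(t\otimes{\rm id})_*[\alpha_{12,s}]$$
is an $SO(\mathbb V_s)$-equivariant map from $H^*(X_s^3)=(\mathbb V_s\oplus\Q^3)^{\otimes3}$ to the harmonic tensors of degree $k$. The latter form an irreducible representation whose highest weight is $k$ times that of $\mathbb V_s$. As $k>3$, the map is zero, which proves the claim.

The same applies to every pair $a<b$. By \eqref{bezout}, the cycle $z=\Pi(C^{\times k})-\mu^{-1}\sum\beta_{ab}$ satisfies $i_*z=0$, and its class is $\Pi(\gamma^k)$. By localization, $z$ is the boundary of a higher Chow cycle on the generic fibre. Apply $\Pi$ to that cycle and spread it out.
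\end{proof}

\section{The boundary map}

\subsection{The $\ell$-adic boundary}

Let $Y$ over $K$ be either an Abelian variety with good reduction, or a power of a $K3$ surface with unramified $\ell$-adic cohomology. An element $\xi\in CH^{m+1}(Y,1)$ has a class in $H^{2m+1}(Y_{\breve K},\Q_\ell(m+1))$. This class vanishes on $\bar Y$: in the first case because of the weights of Frobenius, and in the second because there is no odd cohomology. It therefore defines an element of
$$H^1(\breve K,\HH^m(Y)(1))=\HH^m(Y)\otimes[p],$$
where $[p]$ is the Kummer class of $p$. We write this element as $\partial_\ell\xi\otimes[p]$.

The map $\partial_\ell$ commutes with correspondences and with finite extensions of $K$. Cycle classes are compatible with localization sequences. So if $Y$ has good reduction and $K$ has absolute ramification index $e$, then $e\,\partial_\ell\xi=\cl(\partial\xi)$.

Let $\II(Y)\subset\bigoplus_m\HH^m(Y)$ be the $\Q_\ell$-span of the classes $\partial_\ell\xi$, over all finite extensions of $K$. These spaces are preserved by algebraic correspondences over $\bar K$. They contain the class of every cycle $z$ on $\bar Y$, since it is $\partial_\ell$ of the decomposable element $(z,p)$.

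\begin{lem}\label{descent}
Let $Y$ be a power of an Abelian variety of dimension at most $2$ with good reduction. Then $z\in CH^m(\mathcal Y_p)$ is in the image of $\partial$ if and only if $\cl(z)\in\II(Y)$.
\end{lem}

\begin{proof}
Necessity is clear. Suppose that $\cl(z)\in\II(Y)$. By Theorem \ref{kahn}, over some finite extension $K'$ the cycle $z$ lies in the $\Q_\ell$-span of the image of $\partial$, and hence in the image itself. Since $\partial$ commutes with norms, a non-zero multiple of $z$ is a boundary over $K$.
\end{proof}

\subsection{The boundary in a family}

\begin{lem}\label{units}
Let $\RR$ be a strictly henselian regular local ring of residue characteristic $p$, and let $t_1,\dots,t_r$ be pairwise non-associate prime elements. Then the Kummer classes $[t_a]$ form a basis of $H^1(\RR[1/t_1\cdots t_r],\Q_\ell(1))$. The coefficient of $[t_a]$ in a class is its residue along $t_a=0$.
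\end{lem}

\begin{proof}
The ring $\RR$ is factorial and its unit group is $\ell$-divisible. Apply the Kummer sequence.
\end{proof}

In the next proposition $S$ is any smooth connected variety over $K$ with a point $s_0\in S(K)$. We are given a morphism from $S$ to a fine Siegel moduli scheme $\M$ over $\ZZ_{(p)}$. Let $\mathbf B\to S$ be the resulting Abelian scheme, and assume that $\mathbf B_{s_0}$ has good reduction.

Let $\mathcal Y\to S$ be either $A^n\times S$ or a fibre power of a projective family of $K3$ surfaces. Assume that the sheaf $\mathbb H$ with fibres $\HH^m(Y_s)$ embeds in a direct sum of tensor powers of $\End(V_\ell\mathbf B)$. Finally let $Z=\{f=0\}$ be a smooth divisor through $s_0$, or let $f=1$ and $Z=\emptyset$.

\begin{prop}\label{log}
Let $\xi\in CH^{m+1}(\mathcal Y|_{S\setminus Z},1)$. Let $r\in\mathbb H_{s_0}$ be the class of its boundary along $Z$, with $r=0$ if $Z$ is empty. There is a neighbourhood $\UU$ of $s_0$ in $S(K)$ with the following properties.
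\begin{itemize}
\item All points of $\UU$ have the same reduction in $\M$. Use this to identify the spaces $V_\ell\mathbf B_s$. Then $\mathbb H$ and every lisse subsheaf of $\End(V_\ell\mathbf B)$ have constant fibres on $\UU$, and their sections over $Z$ are constant on $\UU\cap Z$.
\item There is $b\in\mathbb H_{s_0}$ such that
$$\partial_\ell\,\xi_s=v(f(s))\,r+b\qquad\text{for all }s\in\UU\setminus Z.$$
\end{itemize}
\end{prop}

\begin{proof}
We may assume that $S$ is affine and maps into an affine neighbourhood in $\M$ of the reduction of $s_0$. Choose \'etale coordinates $x_1,x_2,\dots$ vanishing at $s_0$, with $x_1=f$ if $Z\neq\emptyset$. A regular function $y$ on $S$ is a convergent power series in these coordinates. If $c$ is large, the substitution $x_a=p^ct_a$ takes $y-y(s_0)$ into $\RR=\breve\OO[[t_1,t_2,\dots]]$.

Apply this to generators of the two coordinate rings. We obtain a morphism $T=\Spec\RR[1/p]\to S$ whose composite with $S\to\M$ extends to $\Spec\RR$. Thus $V_\ell\mathbf B$ is constant on $T$, and is trivialized by reduction. Let $\UU$ be the set of points given by $t_a\in\mathfrak m$. The first assertion follows, because $T$ and its divisor $t_1=0$ are connected.

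The class of $\xi$ vanishes on geometric fibres, so the Leray spectral sequence gives a class in $H^1(S\setminus Z,\mathbb H(1))$. Its residue along $Z$ is the class of the boundary of $\xi$. By Lemma \ref{units}, its pull-back to $T[1/f]$ is $r\otimes[f]+b\otimes[p]$ for some $b$. Restricting to the point $s$ gives the formula.
\end{proof}

\section{New elements in the higher Chow groups}

\begin{thm}\label{K3}
Let $(X,H_0)$ be a polarized $K3$ surface over $K$ with a special space $L$. Suppose that $\bar X$ has a non-zero divisor class of square zero. Then $\Sym^jL\subset\II(X^j)$ for all $j$.
\end{thm}

The proof takes up this section. We may enlarge $K$ freely. If $L=V^{\rm alg}$, decomposable elements suffice, so we assume $L\neq V^{\rm alg}$.

\subsection{An isogenous surface on the divisor $Z$}

Given $j$, let $H$ be a multiple of $H_0$ such that $H^2=2d\geq4$ and $k=2d+1\geq j$. Let $F$ be the rational multiple of the isotropic class for which $H\cdot F=d+1$, and put $C=H-F$. This embeds $\Lambda\otimes\Q$ isometrically in $NS(\bar X)\otimes\Q$. In particular $\gamma$ becomes a non-zero element of $V^{\rm alg}$. Take $S$, $Z$ and $\xi$ from Theorem \ref{cycle}.

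\begin{lem}\label{point}
There are a point $s_0\in Z$ and a Hodge isometry $H^2(X_{s_0},\Q)\simeq H^2(X,\Q)$ which is the identity on $\Lambda$.
\end{lem}

\begin{proof}
Let $s\in Z$. By Witt's theorem the identity of $\Lambda$ extends to an isometry $H^2(X_s,\Q)\simeq H^2(X,\Q)$. With this marking, the periods of the points of $Z$ near $s$ fill an open subset of the period domain of $\Lambda^\perp$. The group $O(\Lambda^\perp)(\mathbb R)$ acts transitively on that domain. Its rational points are dense, since it is generated by reflections. So a rational isometry carries the period of $X$ into the open subset.
\end{proof}

We will use Buskin's theorem \cite{busk}: every Hodge isometry between the rational second cohomology groups of two projective $K3$ surfaces is induced by an algebraic correspondence.

Choose a lattice in $\Cl(V)$ which is self-dual for $\psi$. By \cite[Lemma 2.1.2]{kisi2}, one can choose small levels away from $p$, keeping the stabilizer of the lattice as the level at $p$, such that the map from the Shimura variety $Sh$ of $G$ to the Siegel variety is a closed immersion. Let $\M$ be the Siegel moduli scheme over $\ZZ_{(p)}$ of this level. It classifies triples $(\B,\lambda,\eta)$ up to prime-to-$p$ isogeny, where $\lambda$ is a prime-to-$p$ polarization and $\eta$ a level structure away from $p$. These triples have no automorphisms. Let $y_0=[x,1]\in Sh$, and take $B$ to be the Abelian variety at $y_0$.

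After replacing $S$ by a connected finite \'etale cover, the marking of Lemma \ref{point} gives a period map
$$\phi:S\longrightarrow Sh,\qquad \phi(s_0)=y_0.$$
It is algebraic by Borel's theorem and \'etale by the local Torelli theorem. If $\mathbf B$ is the pull-back of the universal Abelian scheme, then $\mathbb V$ is a sub-variation of $\End H_1(\mathbf B,\Q)$.

Enlarge $K$ so that all these objects and the correspondence of Lemma \ref{point} are defined over $K$, the conditions of Definition \ref{special} hold over $K$, and all endomorphisms of $\bar\B_p$ are defined over $\F$. The inclusion $\mathbb V_\ell\subset\End(V_\ell\mathbf B)$ over $\bar S$ is then Galois equivariant at $s_0$, so it descends to $S$. Thus Proposition \ref{log} applies to $\xi$. We get a neighbourhood $\UU$ of $s_0$ and $b\in\Sym^kV_\ell$ such that
\begin{equation}\label{formula}
\partial_\ell\,\xi_s=v(f(s))\,\Pi(\gamma^k)+b\qquad(s\in\UU\setminus Z).
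\end{equation}

\subsection{Moving off the divisor}

Let $I=Spin(L)$. The inclusion of $L$ gives an algebra map $\Cl(L)\to\End^0(\B_p)$. An element $g\in I(\Q)$ thus acts as a self-quasi-isogeny of $\B_p$. On the Tate modules it acts by an element $g^p\in Spin(V)(\Af)$, so it preserves the polarization.

Let $J\subset I(\Q)$ be the subgroup of elements whose image lies in $(\End(\B_p)\otimes\ZZ_{(p)})^\times$. We give $J$ the $p$-adic topology, in which it is open in $I(\Q)$. By weak approximation, every non-empty open subset of $J$ is Zariski dense in $I$.

Write $y_0=(\B,\lambda,\eta)\in\M(\OO)$. For $g\in J$ put
$$y(g)=(\B,\lambda,g^{-1}\circ\eta).$$
This is a point of $\M(\OO)$, because $g$ commutes with the Galois action on the Tate modules. Over $\C$ it is the point $[x,(g^p)^{-1}]$, so it lies in $Sh(K)$.

\begin{lem}\label{hecke}
The map $y:J\to Sh(K)$ is continuous. Each $y(g)$ has the same reduction as $y_0$, and the tautological quasi-isogeny $\tilde g$ from $B$ to the fibre at $y(g)$ reduces to $g$.
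\end{lem}

\begin{proof}
Modulo $\mathfrak m$, the quasi-isogeny $g$ is an isomorphism from $(\B_p,\lambda,g^{-1}\eta)$ to $(\B_p,\lambda,\eta)$, and it is the only one. This proves the second sentence.

Fix $n$. By Drinfeld's rigidity lemma \cite[Lemma 1.1.3]{katz}, there is $c$ such that every element of $p^c\End(\B_p)$ lifts, uniquely, to $\B\otimes\OO/\mathfrak m^n$. If $g^{-1}g'\equiv1$ modulo $p^c$, then $g^{-1}g'$ and its inverse lift to prime-to-$p$ quasi-isogenies. The lift preserves $\lambda$ and carries $g'^{-1}\eta$ to $g^{-1}\eta$. Hence $y(g)\equiv y(g')$ modulo $\mathfrak m^n$. So $y$ is continuous as a map to $\M(K)$, of which $Sh(K)$ is a closed subspace.
\end{proof}

As $\phi$ is \'etale, there are an open neighbourhood $J'$ of $1$ in $J$ and a continuous map $s:J'\to\UU$ with $s(1)=s_0$ and $\phi(s(g))=y(g)$.

In the complex uniformization $\tilde g$ is the identity of $\Cl(V)$. Hence $u\mapsto\tilde g^{-1}u\tilde g$ is a Hodge isometry
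$$\iota_g:\mathbb V_{s(g)}\longrightarrow V.$$
Extended by $H\mapsto H$, it is algebraic by Buskin's theorem. Identify the fibres of $\mathbb V_\ell$ over $\UU$ with $V_\ell$ by reduction. By Lemma \ref{hecke}, $\iota_g$ then becomes the action of $g^{-1}$ on $V_\ell$. Applying $\iota_g^{\otimes k}$ to \eqref{formula} gives
\begin{equation}\label{moved}
g^{-1}\bigl(v(f(s(g)))\,\Pi(\gamma^k)+b\bigr)\in\II(X^k)\qquad\text{if }s(g)\notin Z.
\end{equation}

\begin{lem}\label{off}
The set of $g\in J'$ with $s(g)\notin Z$ is dense in $J'$.
\end{lem}

\begin{proof}
Suppose $s(g)\in Z$. Then $\gamma$ is a divisor class on $X_{s(g)}$. It corresponds to $\gamma\in V_\ell$, by the first part of Proposition \ref{log}. So $g^{-1}\gamma=\iota_g(\gamma)$ lies in $V^{\rm alg}$. The $I$-orbit of $\gamma$ is the quadric $(u,u)=(\gamma,\gamma)$, which spans $L$. Since $L\neq V^{\rm alg}$, such $g$ lie in a proper Zariski closed subset of $I$. This contains no non-empty open subset of $J'$.
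\end{proof}

\subsection{Computing the boundary}

\begin{proof}[Proof of Theorem \ref{K3}]
The continuous function $g\mapsto f(s(g))$ vanishes at $1$ and is non-zero on a dense set. So there are non-empty open subsets $J_1,J_2\subset J'$ on which its valuation takes constant finite values $v_1\neq v_2$. By \eqref{moved},
$$g^{-1}\bigl(v_a\,\Pi(\gamma^k)+b\bigr)\in\II(X^k)$$
for $g\in J_a$. This is a Zariski closed condition on $g\in I_{\Q_\ell}$, and $J_a$ is Zariski dense. It therefore holds for all $g$, both for $a=1$ and for $a=2$. Subtracting, we find that $\Pi(u^k)\in\II(X^k)$ for all $u$ in the orbit of $\gamma$. The cone over this orbit is Zariski dense in $L$, and $k$-th powers span $\Sym^kL$. Thus
\begin{equation}\label{harm}
\Pi(\Sym^kL)\subset\II(X^k).
\end{equation}

It remains to pass from $k$ to $j$. Write $V=V'\oplus\Q\gamma$ with $V'=\gamma^\perp$, so that $q=q'+\gamma^2/(\gamma,\gamma)$. The substitution $\gamma^2\mapsto-(\gamma,\gamma)q'$ defines a map
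$$\Sym^kV\longrightarrow\Sym^kV'\oplus\gamma\Sym^{k-1}V'\simeq\Sym^kV'\oplus\Sym^{k-1}V'$$
which kills the multiples of $q$. Its two components are algebraic, since $\gamma$ and $q'$ are algebraic classes.

Let $u\in L\cap V'$. This map sends $\Pi(u^j\gamma^{k-j})$ to a non-zero multiple of $u^jq'^{\,a}$, where $a=\lfloor(k-j)/2\rfloor$. By \eqref{harm}, $u^jq'^{\,a}$ lies in $\II(X^{j+2a})$.

Let $\nabla'$ be the Laplacian of $V'$. The operator $\nabla'q'$ is invertible on each $\Sym^nV'$, and its inverse is a polynomial in it. So multiplication by $q'$ has an algebraic left inverse, and $u^j\in\II(X^j)$. The same holds for all smaller exponents. Finally, $L=(L\cap V')\oplus\Q\gamma$ and multiplication by $\gamma$ is algebraic. Hence $\Sym^jL\subset\II(X^j)$.
\end{proof}

\section{The Hodge-$\D$-conjecture for powers of Abelian surfaces}

Let $\mathcal S\subset\HH^m(A^n)$ be the $\Q_\ell$-span of the classes of symmetric cycles over $\bar\F$.

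\begin{proof}[Proof of Theorem \ref{main} and of the first part of Theorem \ref{exact}]
Let $X$ be the Kummer surface of $A$. By Lemma \ref{kummer} and Theorem \ref{K3}, $\Sym^jL_A\subset\II(X^j)$ for all $j$. The Kummer correspondence then gives $\Sym^jL_A\subset\II(A^j)$.

Any divisor class on $\bar\A_p$ has the form $D=ah+u$ with $u\in L_A$. Expanding the product, and using that $h$ lifts to $A$, we get $\cl(D^{\times j})\in\II(A^j)$. Since correspondences preserve $\II$, it follows that $\mathcal S\subset\II(A^n)$. Both statements now follow from Lemma \ref{descent}.
\end{proof}

\subsection{Recognizing symmetric classes}

We recall from \cite{moza} that the Hodge group of a complex Abelian surface is the centralizer of its endomorphisms in $Sp_4$, and that the Hodge classes on its powers are polynomials in divisor classes. Let $G_A\subset SO(V_A)$ be the image of the Hodge group of $A$. It acts on all the spaces $\HH^m(A^n)$. Every $G_A$-equivariant map between them is a $\Q_\ell$-combination of algebraic correspondences.

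\begin{lem}\label{orbit}
Let $u\in L_A\otimes\Q_\ell$ have a closed $G_A$-orbit. Every class $r\in\HH^m(A^n)$ which is fixed by the stabilizer of $u$ in $G_A$ lies in $\mathcal S$.
\end{lem}

\begin{proof}
The map $gu\mapsto gr$ is an equivariant morphism on the orbit. As the orbit is closed and $G_A$ is reductive, it extends to an equivariant polynomial map on $V_{A,\ell}$. Hence $r=\sum_j\phi_j(u^j)$ for equivariant linear maps $\phi_j$.
\end{proof}

\subsection{The generic Abelian surface}

\begin{proof}[Proof of the second part of Theorem \ref{exact}]
Here $G_A=SO(V_A)$. Let $\xi\in CH^{m+1}(A^n,1)$. By Theorem \ref{kahn} it suffices to show that $\partial_\ell\xi\in\mathcal S$.

We first place $\xi$ on a regular model. After enlarging $K$, the surface $A$ gives an $\OO$-point of the moduli scheme $\M$ over $\ZZ_{(p)}$ of principally polarized Abelian surfaces with a full level structure of order at least $3$ and prime to $p$. By hypothesis this embeds the function field $K_0$ of $\M$ in $K$. Let $K_1$ be the algebraic closure of $K_0$ in $K$. It is dense in $K$.

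The cycle $\xi$ is the fibre at a $K$-point of a cycle on $A^n\times S$, for some smooth variety $S$ over $K_1$. \'Etale coordinates show that $S(K_1)$ is dense in $S(K)$. By Proposition \ref{log} with $f=1$, we may therefore assume that $\xi$ is defined over a finite extension of $K_0$ inside $K$.

By \cite[Theorem 8.2]{dejo} there is a projective alteration $\TT\to\M$, with $\TT$ regular, whose function field contains this extension. After enlarging $K$ again, our $\OO$-point lifts to $\TT$, compatibly with the embedding of that extension in $K$. Now replace $\M$ by its strict localization at the point $\bar\A_p$. Replace $\TT$ by the connected component of its base change through which the resulting $\breve\OO$-point passes. The cohomology sheaves of the universal family are constant on $\TT$. So $\xi$ gives a class
$$c\in H^1(U,\HH^m(A^n)(1))$$
on the complement $U$ of a divisor in $\TT$. For a prime divisor $E$ of $\TT$, let $A_E$ be the geometric generic fibre over $E$. The residue $r_E$ of $c$ along $E$ is the class of an algebraic cycle on $A_E^n$, namely the boundary of $\xi$.

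We claim that $r_E\in\mathcal S$ if the image of $E$ in $\M$ is a divisor. There are two cases.
\begin{itemize}
\item \emph{$E$ has characteristic $p$.} Then $A_E$ is the generic Abelian surface in characteristic $p$. Its geometric monodromy is Zariski dense in $Sp_4$, because the moduli spaces with symplectic level $\ell^a$ structure are geometrically irreducible \cite[Chapter IV, \S\S5--6]{fach}. So $r_E$ is invariant, and Lemma \ref{orbit} applies with $u=0$.
\item \emph{$E$ has characteristic $0$.} Then the moduli point of $A_E$ has transcendence degree $2$. So $\End^0(A_E)$ is $\Q$, $\Q\times\Q$ or a real quadratic field, as the other types have at most one modulus. The Hodge group of $A_E$ is therefore the stabilizer in $Sp_4$ of a divisor class $u$ orthogonal to $h$, possibly zero. The class $u$ specializes to an element of $L_A$. Its orbit is a point or a quadric $(w,w)=(u,u)\neq0$, so Lemma \ref{orbit} applies again.
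\end{itemize}

Let $\theta$ be a linear form on $\HH^m(A^n)$ which vanishes on $\mathcal S$. By the claim, the $\Q_\ell$-divisor $\sum\theta(r_E)E$ is exceptional over $\M$. It is the residue of $\theta(c)$, so its class in $H^2(\TT,\Q_\ell(1))$ is zero. It thus has degree zero on every contracted curve, and so do its components with respect to a $\Q$-basis of $\Q_\ell$.

By the negativity lemma \cite[\S2]{bmp}, an exceptional $\Q$-Cartier divisor for a projective birational morphism of normal excellent schemes is zero if it has degree zero on all contracted curves. Applied to the Stein factorization of $\TT\to\M$, this gives $\theta(r_E)=0$ for all $E$. By Lemma \ref{units}, $\theta(c)$ vanishes over the strict local ring of $\TT$ through which our $\breve\OO$-point factors. Hence $\theta(\partial_\ell\xi)=0$. As $\theta$ was arbitrary, $\partial_\ell\xi\in\mathcal S$.
\end{proof}

\begin{rem}\label{fails}
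Every principally polarized Abelian surface over $\F$ has lifts $A$ of transcendence degree $3$. For these, and $K$ large enough, $\partial:CH^2(A^2,1)\to CH^1(\A_p^2)$ is not surjective. Indeed, $\End^0(\bar\A_p)$ has dimension at least $4$ by \cite{tate}, so it contains a non-zero Rosati-skew element. The corresponding divisor class on $\bar\A_p^2$ lies in the adjoint representation of $SO(V_A)$, which occurs in no $\Sym^jV_A$.
\end{rem}

\section{Some applications}

\subsection{Surjectivity in all degrees}

\begin{proof}[Proof of Corollary \ref{powers}]
For $i>1$ the target is zero, by Theorem \ref{kahn}. For $i=1$, by Lemma \ref{descent}, we must show that every Frobenius invariant class lies in $\II(A^n)$. The case of an elliptic curve $E$ follows from that of $E\times E$, so let $A$ be a surface.

After enlarging $K$, Frobenius generates a Zariski dense subgroup of a torus $P\subset G_{A,\Q_\ell}$. By Tate's theorem, $V_{A,\ell}^P=L_A\otimes\Q_\ell$. We use Lemma \ref{orbit} and the inclusion $\mathcal S\subset\II(A^n)$.
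\begin{itemize}
\item \emph{Picard number $3$.} Then $G_A=SO(T_A)$, where $T_A\subset V_A$ is the transcendental part, of dimension $3$. If $P\neq1$, it is the stabilizer of a non-isotropic vector $u\in T_{A,\ell}$, and the lemma applies. If $P=1$, the lemma applies to every non-isotropic $u\in T_{A,\ell}$. The classes so obtained span $\HH^m(A^n)$, because every irreducible representation of $SO_3$ has a zero weight.

\item \emph{Complex multiplication, with $P=G_A$ or $P=1$.} Here $G_A$ is a torus. If $P=G_A$, take $u=0$. If $P=1$, take a general $u\in V_{A,\ell}$. Its stabilizer is trivial since $V_A$ is faithful, and its orbit is closed since $V_A$ is self-dual.

\item \emph{Complex multiplication, otherwise.} Frobenius lies in the algebra of complex multiplications, so $P$ is defined over $\Q$. If $A$ is geometrically simple, or isogenous to the square of an elliptic curve, then $G_A$ has no non-trivial proper subtorus over $\Q$. So $A$ is isogenous to $E_1\times E_2$, with different CM fields. We may assume that $E_1$ has supersingular and $E_2$ ordinary reduction. An invariant class is then a sum of products of an even class on $E_1^n$ with an algebraic class on $E_2^n$. The first factor lies in $\II(E_1^n)$, by the previous case for $E_1\times E_1$.
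\end{itemize}
A surface of Picard number $4$ has complex multiplication, so all cases are covered.
\end{proof}

\subsection{$K3$ surfaces}

Theorem \ref{K3} is not confined to Kummer surfaces. For other $K3$ surfaces we do not have Theorem \ref{kahn}, so we state the result in cohomology.

\begin{cor}
Let $p$ be odd. Let $X$ be a $K3$ surface over $K$ with a smooth projective model, carrying an ample class $H_0$ which is primitive on the geometric special fibre. Suppose that $\bar X$ has a genus one fibration, as it does if its Picard number is at least $5$. Then for every $j$ and every divisor $D$ on the special fibre, $\cl(D^{\times j})$ is a $\Q_\ell$-combination of classes of boundaries of elements of $CH^{j+1}(X^j,1)$.
\end{cor}

\begin{proof}
Madapusi Pera \cite{mada} extends the Kuga--Satake construction for primitively polarized $K3$ surfaces over $\ZZ[1/2]$. After a finite extension, $B$ extends to an Abelian scheme, the embedding of the primitive prime-to-$p$ cohomology extends over $\OO$, and the divisor classes orthogonal to $H_0$ on the geometric special fibre are realized by endomorphisms of $\bar\B_p$. These classes thus form a special space. Apply Theorem \ref{K3}, expand $D=aH_0+u$ as before, and take norms down to $K$.
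\end{proof}

\end{document}
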